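\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\adeg}{\widehat{\deg}}

\begin{document}

\title{Cycles of positive height for CM forms of weight six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
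Let $p\neq 2,5$ be a prime and let $\lambda_0$ be the Hecke character of $\Q(\mu_p)$ attached to the curve $y^p=x(x-1)$. On the motive of $\lambda_0^5$, a CM form of parallel weight six, we construct a homologically trivial cycle of codimension three defined over $\Q$. We prove that its Beilinson--Bloch height is positive and that its $p$-adic Abel--Jacobi image is nonzero, even locally at $p$.

The cycle comes from the five-term relation and belongs to a five-parameter family. Unlike Heegner cycles, these cycles are insensitive to the functional equation. They give infinitely many CM motives with $h^{5,0}\neq0$ and root number $+1$ whose Griffiths group and Bloch--Kato Selmer group have positive rank.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}

The Birch--Swinnerton-Dyer formula in analytic rank one is known at most split primes for a large class of CM abelian varieties \cite{Cas}, and it has been announced in full for elliptic curves over $\Q$ \cite{OAI}. As pointed out in \cite{Cas}, the corresponding results for CM forms of higher weight depend on two open conjectures: non-degeneracy of the height pairing, and injectivity of the $p$-adic Abel--Jacobi map. The method of \emph{op.\,cit.} also needs the Abel--Jacobi class to survive localization at $p$. In this paper we construct cycles in weight six for which the height and the localized Abel--Jacobi class can both be shown to be nonzero, without any information on $L$-functions.

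Let $p$ be an odd prime and put $K=\Q(\mu_p)$. Let $b=(b_i)_{i\in\Z/5}$ be integers, and set
\[
a_i=-b_{i-1}-b_{i+1},\qquad c_i=-a_i-b_i,\qquad \Delta(b)=\sum_{i\in\Z/5}b_{i-1}b_ib_{i+1}.
\]
We call $b$ \emph{admissible} if $p\nmid\Delta(b)\prod_ia_ib_ic_i$. Let $C_i/\Q$ be the smooth projective curve
\[
y_i^p=u_i^{a_i}(1-u_i)^{b_i},
\]
let $\lambda_i$ be its Jacobi sum Hecke character, and let
\[
\Phi_i=\bigl\{t\in(\Z/p)^\times:\ \{ta_i/p\}+\{tb_i/p\}+\{tc_i/p\}=1\bigr\}
\]
be its CM type, where $\{\cdot\}$ is the fractional part. In $X=\prod_iC_i$, let $Z$ be the closure of the surface
\begin{equation}\label{eq:Z}
u_i\neq0,1,\infty,\qquad 1-u_i=u_{i-1}u_{i+1}\quad(i\in\Z/5),\qquad y_1y_2y_3y_4y_5=1.
\end{equation}
The group $\mu_p^5$ acts on $X$, and an idempotent $e\in\Q[\mu_p^5]$ cuts out of $h^5(X)$ the motive of $\lambda=\prod_i\lambda_i$ (see \S\ref{subsec:five}). Our cycle is
\[
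z=eZ\in\mathrm{CH}^3(X)_\Q .
\]
It is homologically trivial and primitive. Put $V=e\rH^5(X_{\overline\Q},\Q_p(3))$, so that $L(V,s)=L(\lambda,s+3)$. We write $\AJ_p(z)\in\rH^1_f(\Q,V)$ for the Abel--Jacobi image of $z$. We write $\langle\cdot,\cdot\rangle$ for the Beilinson--Bloch height, with the sign for which Beilinson's index conjecture \cite{Bei} predicts positivity on primitive cycles.

The simplest case is $b=(1,1,1,1,1)$. Each $C_i$ is then isomorphic to the curve $y^p=x(x-1)$, whose character we denote by $\lambda_0$. The character $\lambda=\lambda_0^5$ corresponds to a CM Hilbert newform of parallel weight six over the real subfield of $K$.

\begin{thmintro}\label{thmA}
Let $p\neq2,5$ and $b=(1,1,1,1,1)$. Then:
\begin{itemize}
\item[(i)] $\langle z,z\rangle\geq\frac14p^4\log p$;
\item[(ii)] the image of $\AJ_p(z)$ in $\rH^1_f(\Q_p,V)$ is nonzero;
\item[(iii)] $z$ has infinite order modulo algebraic equivalence over $\overline\Q$.
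\end{itemize}
\end{thmintro}

This is a special case of the next result. For $t\in\bigcap_i\Phi_i$, let $\omega_t$ be the holomorphic $5$-form on $X$ defined in \S\ref{subsec:prim}. Let $\log_{\rm BK}$ denote the Bloch--Kato logarithm at $p$.

\begin{thmintro}\label{thmB}
Let $b$ be admissible.
\begin{itemize}
\item[(i)] If $\Phi_1=\Phi_2=\Phi_3$, then $\langle z,z\rangle\geq\frac14p^4\log p$.
\item[(ii)] If $t\in\bigcap_i\Phi_i$, then
\[
\log_{\rm BK}\AJ_p(z)(\omega_t)\equiv\pm\frac{p^7}{t^3\Delta(b)}\pmod{p^8}.
\]
In particular $\rH^1_f(\Q,V)\neq0$. Moreover, $z$ has infinite order modulo algebraic equivalence over $\overline\Q$.
\end{itemize}
\end{thmintro}

\begin{rem}\label{rem:ex}\hfill
\begin{enumerate}
\item Part (i) applies to $b=(m,n,n,m,-2n)$ whenever $p\nmid mn(m+n)$. Indeed, $\Delta(b)=-2mn(m+n)$, and the first four triples $(a_i,b_i,c_i)$ are permutations of $(m,n,-m-n)$. Thus every Fermat quotient of degree $p$ occurs.
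\item The hypothesis of (ii) says that the motive has $h^{5,0}\neq0$. It holds with $t=1$ if $b_i>0$, $c_i>0$ and $b_i+c_i<p$ for all $i$. For large $p$ this is a positive proportion of all $b\bmod p$.
\end{enumerate}
\end{rem}

Theorem~\ref{thmB} has no hypothesis on the sign of the functional equation, and the sign $+1$ does occur.

\begin{thmintro}\label{thmC}
Suppose $\bigl(\frac{-2}{p}\bigr)=\bigl(\frac{10}{p}\bigr)=-1$. Then the characters $\lambda$ attached to $b=(1,1,1,1,1)$ and to $b=(1,1,1,1,-2)$ have opposite root numbers, and the conclusions of Theorem~\ref{thmA} hold for both.

Hence infinitely many CM motives with $h^{5,0}\neq0$ and root number $+1$ carry a rational cycle of positive height with nonzero class in the Bloch--Kato Selmer group.
\end{thmintro}

The conjectures of Beilinson--Bloch and Bloch--Kato therefore predict that these motives have analytic rank at least two.

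The model for these results is the theorem of Gross--Rohrlich \cite{GR}, who found rational points of infinite order on Jacobians of Fermat quotients for both root numbers. Ceresa cycles of Fermat curves and of their quotients, which belong to $\rH^3$, were studied by Harris \cite{Har}, Bloch \cite{Blo1}, Otsubo \cite{Ots} and others. For Heegner cycles of higher weight, Abel--Jacobi images are controlled by $p$-adic $L$-values \cite{BDP,CH} and heights by central derivatives \cite{Zh97,LS}. Those results concern the sign $-1$, and they give the sign of a height only where the derivative can be estimated. Gao--Zhang \cite{GZ} prove positivity of Gross--Schoen heights for sufficiently general curves. For Ceresa cycles of higher dimension, positivity is formulated as a conjecture in \cite{Gu}.

\subsection{About the proofs}

Both parts of Theorem~\ref{thmB} depend on the position of $Z$ modulo $p$. The curve $C_i$ has potentially good reduction at $p$, and all of its cohomology sits above one small disc around the critical point $\xi_i$ of $u^{a_i}(1-u)^{b_i}$ \cite{CM}. The condition $p\nmid\Delta(b)$ says that $(\xi_1,\xi_2,\xi_3)$ violates the five-term relation modulo $p$. So no point of $Z$ lies above all three discs.

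For the height, we write each isotypic component as the intersection number of five arithmetic divisors on $Z\times Z$. This follows an idea of Bloch \cite{Blo2} and S.-W.~Zhang \cite{Zh10}. Since $(u_4,u_5)$ are birational coordinates, two of the divisors cut out only graphs of automorphisms of $Z$, apart from boundary and vertical terms. The other three divisors annihilate these extra terms. What remains is an intersection of three nef divisors on $Z$, which we bound from below by the Hodge index theorem for divisors.

For the Abel--Jacobi image, we use that $Z$ lies in a $p$-adic tube on which $\omega_t$ is exact. The $p$-adic integral computing $\AJ_p(z)$, in the spirit of \cite{Bes}, then reduces to a single Grothendieck residue.

\subsection{About the hypotheses}

Our results concern the cycles $z$ only. We do not prove Beilinson's index conjecture or the injectivity of $\AJ_p$ on the whole Chow group, nor the Tamagawa number conjecture for these motives. When the root number is $+1$, the vanishing of $L(\lambda,3)$ remains a prediction.

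The equality of three CM types in Theorem~\ref{thmB}(i) serves to remove archimedean terms whose size we do not control. The prime $5$ is excluded from Theorem~\ref{thmA} because $\Delta(1,1,1,1,1)=5$.

\section{The cycles}

From now on $b$ is admissible, and $|p|=p^{-1}$.

\subsection{Fermat quotients}\label{subsec:fermat}

The curve $C_i$ has genus $(p-1)/2$, and $\mu_p$ acts on it by multiplying $y_i$. The three points above $u_i=0,1,\infty$ are fixed, and we call them the \emph{cusps}. Each non-trivial character of $\mu_p$ occurs exactly once in $\rH^1(C_i)$. Its eigenspace consists of holomorphic forms if the character is $\zeta\mapsto\zeta^t$ with $t\in\Phi_i$, and of antiholomorphic forms otherwise. Over $\Z[1/p]$ the curve has a smooth model, in which the complement of the cusps is the Kummer cover of $\PP^1\smallsetminus\{0,1,\infty\}$.

Put
\[
\xi_i=-a_i/c_i\in\Z_p^\times,\qquad \rho=p^{-p/(2p-2)}.
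\]
The following lemma is well known (see \cite{CM}).

\begin{lemma}\label{lem:red}
Over $\overline\Q_p$ the curve $C_i$ has good reduction, with supersingular special fibre $W^p-W=T^2$. The residue disc of the point at infinity is
\[
D_i=\{|u_i-\xi_i|>\rho\}\subset C_i .
\]
\end{lemma}

\begin{proof}
For $f(u)=u^{a_i}(1-u)^{b_i}$ we have $f(\xi_i+s)/f(\xi_i)\in1+\kappa s^2+s^3\Z_p[\![s]\!]$, where $\kappa=c_i^3/(2a_ib_i)$ is a unit. Let $\varpi^{p-1}=-p$, and substitute
\[
s=(\varpi^p/\kappa)^{1/2}T,\qquad y_i=f(\xi_i)^{1/p}(1+\varpi W).
\]
The affinoid $|s|\leq\rho$ then has smooth reduction $W^p-W=T^2$, which has the same genus as $C_i$ and one point at infinity. Its Frobenius eigenvalues are quadratic Gauss sums up to sign, so it is supersingular.
\end{proof}

\subsection{The five-term relation}\label{subsec:five}

Let $\mathcal M$ be the scheme over $\Z$ defined by the conditions on the $u_i$ in \eqref{eq:Z}; it is the moduli space $\mathcal M_{0,5}$. In terms of $x=u_1$ and $y=u_3$,
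\begin{equation}\label{eq:xy}
u_2=1-xy,\qquad u_4=\frac{1-y}{1-xy},\qquad u_5=\frac{1-x}{1-xy}.
\end{equation}
We shall use two properties, both immediate from the equations.
\begin{itemize}
\item The map $(u_1,u_2,u_3)$ identifies $\mathcal M$ with the closed subscheme $1-u_2=u_1u_3$ of $(\PP^1\smallsetminus\{0,1,\infty\})^3$.
\item Any two of the $u_i$ define an open immersion of $\mathcal M$ into the plane.
\end{itemize}

Let $G=\mu_p^5$, let $N:G\to\mu_p$ be the product map, and put $H=\ker N$. On $\mathcal M$ we have
\[
\prod_iu_i^{a_i}(1-u_i)^{b_i}=\prod_iu_i^{a_i+b_{i-1}+b_{i+1}}=1 .
\]
Hence \eqref{eq:Z} defines an $H$-torsor over $\mathcal M[1/p]$. In particular, the projection $Z\to C_i\times C_j$ has degree $p^2$ for $i\neq j$.

For a non-trivial character $\tau:\mu_p\to\C^\times$, put
\[
e_\tau=p^{-5}\sum_{g\in G}\tau(Ng)^{-1}g,\qquad z_\tau=e_\tau Z,\qquad e=\sum_{\tau\neq1}e_\tau .
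\]
The idempotent $e$ has rational coefficients and is defined over $\Q$. By the K\"unneth formula, $e\rH^*(X)$ lies in $\bigotimes_i\rH^1(C_i)\subset\rH^5(X)$ and has rank one over $e\Q[G]\simeq K$. Thus $z=eZ$ is homologically trivial. It is also primitive. Indeed, the divisors $\pr_i^{-1}(\text{cusp})$ are $G$-stable and their sum is ample, while $e$ annihilates every cycle supported on one of them.

\subsection{Integral models}

Choose a number field $F\supset K$ over which each $C_i$ has a smooth projective model $\cC_i/\cO_F$. The action of $\mu_p$ extends to $\cC_i$. Let $\cZ$ be the closure of $Z$ in $\cX=\prod_i\cC_i$. Let $\cZ^\circ\subset\cZ$ be the open subscheme where none of the first three coordinates lies on the closure of a cusp.

Expanding the definitions, we find
\begin{equation}\label{eq:delta}
\delta:=1-\xi_2-\xi_1\xi_3=-\frac{b_2c_1c_3+a_1a_3c_2}{c_1c_2c_3}=-\frac{\Delta(b)}{c_1c_2c_3}\in\Z_p^\times .
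\end{equation}

\begin{lemma}\label{lem:avoid}\hfill
\begin{itemize}
\item[(i)] At every $p$-adic point of a $G$-translate of $Z$, we have $|u_i-\xi_i|\geq1$ for some $i\in\{1,2,3\}$.
\item[(ii)] The scheme $\cZ^\circ$ has no points above $p$, and it is the $H$-torsor \eqref{eq:Z} over $\mathcal M_{\cO_F[1/p]}$.
\end{itemize}
\end{lemma}

\begin{proof}
If (i) failed, the relation $1-u_2=u_1u_3$ would give $|\delta|<1$.

By flatness, a closed point of $\cZ$ above $p$ is the reduction of a $p$-adic point of $Z$. By (i) and Lemma~\ref{lem:red}, one of its first three coordinates is the point at infinity, which is the reduction of the cusps. Away from $p$, the torsor \eqref{eq:Z} is smooth over the base and finite over $(\PP^1\smallsetminus\{0,1,\infty\})^3$. It is therefore the closure of its generic fibre in the relevant open subscheme of $\cX$.
\end{proof}

\section{Heights}

\subsection{Arithmetic projectors}

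We use the arithmetic Chow groups of \cite{GS} with complex coefficients, and we divide all arithmetic degrees by $[F:\Q]$. The curvature of a class $\hat x$ is denoted by $\omega(\hat x)$. Since $\cX$ is smooth over $\cO_F$, the height is
\[
\langle z,z\rangle=(-1)^3\,\adeg(\hat z\cdot\hat z),
\]
where $\hat z$ is the closure of $z$ with a Green current such that $\omega(\hat z)=0$.

We write $(\hat x\,|\,\cT)$ for the height of a cycle $\cT$ with respect to $\hat x$, as in \cite[\S2.3]{BGS}. Up to our normalization, it satisfies
\begin{align}
\adeg(\hat x\cdot(\cT,g))&=(\hat x\,|\,\cT)+\tfrac12\int g\wedge\omega(\hat x),\label{eq:BGS1}\\
(\hat x\cdot\hat M\,|\,\cT)&=(\hat x\,|\,\mathrm{div}\,s)-\int_{\cT(\C)}\log\|s\|\,\omega(\hat x).\label{eq:BGS2}
\end{align}
In the second formula $\cT$ is integral, and $s$ is a nonzero rational section on $\cT$ of the hermitian line bundle $\hat M$.

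Fix $\tau\neq1$. For $\zeta\in\mu_p$, let $\hat\Gamma_{i,\zeta}$ be the graph $\{(P,\zeta P)\}\subset\cC_i\times\cC_i$, with the metric obtained by translating Arakelov's metric on the diagonal. Let $j$ denote the diagonal embedding, and put
\[
\hat e_i=p^{-1}\sum_{\zeta\in\mu_p}\tau(\zeta)^{-1}\hat\Gamma_{i,\zeta},\qquad \hat L_i=-j^*\hat e_i .
\]
Arakelov's metric is symmetric and invariant under automorphisms of the curve, so
\begin{equation}\label{eq:equiv}
(\zeta,\zeta')^*\hat e_i=\tau(\zeta/\zeta')\,\hat e_i .
\end{equation}
In particular, $\hat e_i$ restricts to zero where either coordinate lies on the closure of a cusp.

Arakelov's formula for the curvature of the diagonal (see \cite{Fal}) shows that, at each complex embedding of $F$,
\begin{equation}\label{eq:curv}
\omega(\hat e_i)=-\frac{\nu_i(P)\wedge\overline{\nu_i}(P')}{\int_{C_i}\nu_i\wedge\overline{\nu_i}} .
\end{equation}
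Here $\nu_i$ spans the harmonic $1$-forms with $\zeta^*\nu_i=\tau(\zeta)\nu_i$. Let $\hat e=\hat e_1\cdots\hat e_5$, viewed on $\cX\times\cX$.

\begin{lemma}\label{lem:poincare}
The cycle $z_\tau$ has a lift $\hat z_\tau$ with zero curvature such that $g_*\hat z_\tau=\tau(Ng)\hat z_\tau$ for $g\in G$, and
\[
\adeg(\hat z_\tau\cdot\overline{\hat z_\tau})=(\hat e\,|\,\cZ\times\cZ).
\]
\end{lemma}

\begin{proof}
Choose a lift $\hat Z=(\cZ,g_Z)$ and put $\hat z_\tau=\pr_{2*}(\hat e\cdot\pr_1^*\hat Z)$. Its underlying cycle is $e_\tau\cZ$, and its equivariance follows from \eqref{eq:equiv}. The form $\omega(\hat e)$ has degree $5$ in each factor of $X\times X$, whereas $\delta_Z$ and $\omega(\hat Z)$ have degree $6$. Since $5+6>10$, the curvature of $\hat z_\tau$ vanishes.

By \eqref{eq:BGS1} and equivariance,
\[
\adeg(\hat z_\tau\cdot\overline{\hat z_\tau})=p^{-5}\sum_g\tau(Ng)\,(\hat z_\tau\,|\,g\cZ)=(\hat z_\tau\,|\,\cZ)=\adeg(\hat e\cdot\pr_1^*\hat Z\cdot\pr_2^*\hat Z).
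\]
The class $\pr_1^*\hat Z\cdot\pr_2^*\hat Z$ is represented by $\cZ\times\cZ$ with the Green current $g_Z\boxtimes\delta_Z+\omega(\hat Z)\boxtimes g_Z$. The product of this current with $\omega(\hat e)$ vanishes by the same count of degrees, so \eqref{eq:BGS1} concludes the proof.
\end{proof}

\begin{lemma}\label{lem:nef}
The class $\hat L_i$ has real coefficients, has degree one on $C_i$, and is nef.
\end{lemma}

\begin{proof}
It is real because $j^*\hat\Gamma_{i,\zeta}=j^*\hat\Gamma_{i,\zeta^{-1}}$. By \eqref{eq:curv} its curvature is semipositive of mass one. Hence it has degree one on every fibre of $\cC_i$, and these fibres are irreducible.

For a point $P\in C_i(\overline\Q)$, the argument of Lemma~\ref{lem:poincare} identifies the height $(\hat L_i\,|\,\overline P)$ with $-\adeg(\hat P_\tau\cdot\overline{\hat P_\tau})$. Here $\hat P_\tau$ is a lift with zero curvature of the degree zero divisor $p^{-1}\sum_\zeta\tau(\zeta)^{-1}\zeta P$. This number is non-negative by the Faltings--Hriljac theorem \cite{Fal}.
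\end{proof}

\subsection{The height formula}

Put $h_\tau=(\hat L_1\hat L_2\hat L_3\,|\,\cZ)$.

\begin{prop}\label{prop:height}
If $\Phi_1=\Phi_2=\Phi_3$, then $-\adeg(\hat z_\tau\cdot\overline{\hat z_\tau})=p^2h_\tau$.
\end{prop}

\begin{proof}
Let $\hat x=\hat e_1\hat e_2\hat e_3$. At each complex embedding of $F$, the forms $\nu_1,\nu_2,\nu_3$ are all holomorphic or all antiholomorphic. Thus $\nu_1\wedge\nu_2\wedge\nu_3$ vanishes on every subvariety of the surface $Z$, and $\omega(\hat x)$ vanishes on every subvariety of $Z\times Z$.

By \eqref{eq:BGS2}, the function $I(\cT)=(\hat x\,|\,\cT)$ on three-dimensional cycles of $\cZ\times\cZ$ therefore vanishes on principal divisors. So it is defined on $\mathrm{CH}_3(\cZ\times\cZ)$. Two more applications of \eqref{eq:BGS2} give
\begin{equation}\label{eq:I}
(\hat e\,|\,\cZ\times\cZ)=p^{-2}\sum_{\zeta,\zeta'}\tau(\zeta\zeta')^{-1}\,I\bigl(\Gamma_{4,\zeta}\cdot\Gamma_{5,\zeta'}\cdot[\cZ\times\cZ]\bigr).
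\end{equation}

If an integral subscheme $\cT$ lies outside $\cZ^\circ\times\cZ^\circ$, then one of $\hat e_1,\hat e_2,\hat e_3$ restricts to zero on it, and $I(\cT)=0$. By the localization sequence, $I$ factors through $\mathrm{CH}_3(\cZ^\circ\times\cZ^\circ)$.

By Lemma~\ref{lem:avoid}(ii), the map $\cZ^\circ\to\cC_4\times\cC_5$ is \'etale. Moreover, two points of $\cZ^\circ$ with the same $(u_4,u_5)$ differ by a unique element of $H$. Hence on $\cZ^\circ\times\cZ^\circ$ the divisors $\Gamma_{4,\zeta}$ and $\Gamma_{5,\zeta'}$ meet transversally, along the graphs of those $g\in H$ with $(g_4,g_5)=(\zeta,\zeta')$. By \eqref{eq:equiv}, the value of $I$ on the graph of $g$ is $-\tau(g_1g_2g_3)^{-1}h_\tau$. So \eqref{eq:I} equals
\[
-p^{-2}\sum_{g\in H}\tau(Ng)^{-1}h_\tau=-p^2h_\tau,
\]
and we conclude by Lemma~\ref{lem:poincare}.
\end{proof}

\subsection{A lower bound}

We need the arithmetic Hodge index theorem for divisors \cite{Mor}, \cite[Thm.~1.3]{YZ}, in the following form. Let $\hat M$ and $\hat L$ be integrable adelic $\mathbb R$-divisors on a normal projective surface over $\overline\Q$. Suppose that $\hat L$ is nef, that $L$ is not numerically trivial, and that $M\cdot L=0$. Then
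\begin{equation}\label{eq:HI}
\hat M^2\cdot\hat L\leq0 .
\end{equation}
This follows from the case of $\Q$-divisors with $\hat L$ ample: approximate $\hat L$ by ample classes, and correct $\hat M$ by a small multiple of a fixed ample class.

\begin{prop}\label{prop:lower}
We have $h_\tau\geq\dfrac{p^2\log p}{4(p-1)}$.
\end{prop}

\begin{proof}
All intersection numbers in this proof are taken on $Z$. Put $\ell=-\log\rho$. At each place above $p$, consider the function
\[
\phi=\log\max(|u_1-\xi_1|,1)-\log\max(|u_1-\xi_1|,\rho),
\]
and set $\phi=0$ at the other places. It vanishes where $|u_1-\xi_1|\geq1$, and it equals $\ell$ where $|u_1-\xi_1|\leq\rho$. Let $\hat\phi$ be the trivial bundle with $-\log\|1\|=\phi$. It is the difference of two semipositive metrics on $u_1^*\cO(1)$, attached to the discs of radius $1$ and $\rho$ around $\xi_1$.

We compute with the measures of \cite{CL}. Since $u_1^*\cO(1)\cdot L_3=p^3$, we have
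\[
\hat\phi^2\cdot\hat L_3=-p^3\ell .
\]
For $i=1,2$, the measure $c_1(\hat L_i)c_1(\hat L_3)$ has mass $p^2$. It is supported on points that reduce to the generic points of the special fibres of both $\cC_i$ and $\cC_3$. By Lemma~\ref{lem:red}, such points satisfy $|u_i-\xi_i|=|u_3-\xi_3|=\rho$. For $i=1$ this gives $\phi=\ell$. For $i=2$ it gives $\phi=0$, by Lemma~\ref{lem:avoid}(i). Thus
\[
\hat\phi\cdot(\hat L_1-\hat L_2)\cdot\hat L_3=p^2\ell .
\]

We have $(L_1-L_2)\cdot L_3=0$ on each geometric component of $Z$, since $H$ permutes the components transitively. Apply \eqref{eq:HI} on their normalizations, with $\hat M=\hat L_1-\hat L_2+p^{-1}\hat\phi$ and $\hat L=\hat L_3$. Summing over the components, we obtain
\[
0\geq\hat L_1^2\hat L_3+\hat L_2^2\hat L_3-2h_\tau+2p\ell-p\ell .
\]
The first two terms are non-negative by Lemma~\ref{lem:nef}. Hence $h_\tau\geq p\ell/2$, as claimed.
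\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}(i)]
Take $\hat z=\sum_\tau\hat z_\tau$, using the same real Green current $g_Z$ for all $\tau$. Then $\overline{\hat z_\tau}=\hat z_{\tau^{-1}}$. By equivariance, $\hat z_\tau$ and $\hat z_{\tau'}$ are orthogonal unless $\tau\tau'=1$. Propositions~\ref{prop:height} and \ref{prop:lower} now give
\[
\langle z,z\rangle=p^2\sum_{\tau\neq1}h_\tau\geq\tfrac14p^4\log p.\qedhere
\]
\end{proof}

\section{The $p$-adic Abel--Jacobi image}

In this section we fix an integer $t$ representing an element of $\bigcap_i\Phi_i$. We no longer assume that any of the CM types are equal.

\subsection{Primitives}\label{subsec:prim}

Let $\alpha_i,\beta_i,\gamma_i$ be the fractional parts of $ta_i/p$, $tb_i/p$, $tc_i/p$, so that $\alpha_i+\beta_i+\gamma_i=1$. Put
\[
\theta_i=y_i^t\,u_i^{-\lfloor ta_i/p\rfloor}(1-u_i)^{-\lfloor tb_i/p\rfloor},\qquad
\omega_{t,i}=\frac{\theta_i\,du_i}{u_i(1-u_i)},\qquad
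\omega_t=\omega_{t,1}\wedge\dots\wedge\omega_{t,5}.
\]
Thus $\theta_i$ is a branch of $u_i^{\alpha_i}(1-u_i)^{\beta_i}$, and $\omega_{t,i}$ is holomorphic on $C_i$.

On the open disc $D_i$, the form $\omega_{t,i}$ has a unique primitive $F_i$ in the same $\mu_p$-eigenspace. Put $w_i=(u_i-\xi_i)^{-1}$.

\begin{lemma}\label{lem:prim}
We have $F_i=\gamma_i^{-1}\theta_i\psi_i$, where $\psi_i\in w_i+pw_i^2\Z_p[\![w_i]\!]$ converges for $|w_i|<\rho^{-1}$.
\end{lemma}

\begin{proof}
We drop the index $i$. The function $F$ vanishes at the cusps, to an order congruent modulo $p$ to the order of $\theta$. The function $\theta$ has zeros of order less than $p$ above $0$ and $1$, and a pole above $\infty$. Hence $\psi=\gamma F/\theta$ is an analytic function of $w$ on $|w|<\rho^{-1}$, and it vanishes at $w=0$. It satisfies
\[
u(1-u)\psi'+(\alpha-(\alpha+\beta)u)\psi=\gamma .
\]
Writing $\psi=\sum_{n\geq0}m_nu^{-n-1}$, we get $m_0=1$ and
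\[
\frac{m_n}{m_{n-1}}=\frac{pn-p\alpha}{pn+p\gamma}\equiv-\frac ac=\xi\pmod p .
\]
So $\psi\equiv(u-\xi)^{-1}$ modulo $p$ in the ring $\Z_p[\![u^{-1}]\!]=\Z_p[\![w]\!]$, with leading coefficient $1$.
\end{proof}

\begin{lemma}\label{lem:form}
On $Z$, in the coordinates \eqref{eq:xy}, we have
\[
\theta_1\theta_2\theta_3\;\omega_{t,4}\wedge\omega_{t,5}=-dx\wedge dy .
\]
\end{lemma}

\begin{proof}
We have $a_i+b_{i-1}+b_{i+1}=0$ and $a_i+c_{i-2}+c_{i+2}=0$. So the ten numbers
\[
\alpha_i+\beta_{i-1}+\beta_{i+1},\qquad \alpha_i+\gamma_{i-2}+\gamma_{i+2}
\]
are positive integers. Their sum is $10$, so each of them is $1$. On $Z$ it follows that
\[
\prod_i\theta_i=\prod_iu_i^{\alpha_i+\beta_{i-1}+\beta_{i+1}}=\prod_iu_i=\frac{xy(1-x)(1-y)}{1-xy}.
\]
On the other hand,
\begin{align*}
\frac{du_4}{u_4(1-u_4)}\wedge\frac{du_5}{u_5(1-u_5)}
&=\Bigl(\frac{dx}{1-x}-\frac{dy}{y(1-y)}\Bigr)\wedge\Bigl(\frac{dy}{1-y}-\frac{dx}{x(1-x)}\Bigr)\\
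&=-\frac{(1-xy)\,dx\wedge dy}{xy(1-x)(1-y)} .\qedhere
\end{align*}
\end{proof}

\subsection{A tube containing the cycle}

Let $Y\to X$ be a $G$-equivariant resolution of $\bigcup_{g\in G}gZ$, over a finite extension $E$ of $\Q_p$. Since $e\rH^4(X)=0$ and $\rH^5(Y)=0$, there is an exact sequence
\begin{equation}\label{eq:ext}
0\to e\rH^4(Y)\to e\rH^5(X,Y)\to e\rH^5(X)\to0
\end{equation}
in each of the usual cohomology theories. Let $\mathcal E$ be its push-out along the trace map $\int_z:e\rH^4(Y)\to\Q_p(-2)$.

In \'etale cohomology, $\mathcal E$ is dual, up to sign and twist, to the extension defining $\AJ_p(z)$ \cite[\S9]{Jan}. The class $\AJ_p(z)$ lies in $\rH^1_f$ because $X$ has potentially good reduction everywhere (see \cite{Nek}). By Lemma~\ref{lem:red}, Frobenius has the single slope $5/2$ on $e\rH^5(X)$, while its slope on $\Q_p(-2)$ is $2$. So the filtered $\varphi$-module of $\mathcal E$ has a unique $\varphi$-equivariant splitting $s_\varphi$. The form $\omega_t$ also has a unique lift $\tilde\omega_t\in\mathrm{Fil}^3$. By the usual description of the logarithm (see \cite[\S3.3]{BDP}),
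\begin{equation}\label{eq:log}
\log_{\rm BK}\AJ_p(z)(\omega_t)=\pm\bigl(s_\varphi(\omega_t)-\tilde\omega_t\bigr).
\end{equation}

To compute $s_\varphi$ we use the overconvergent Hyodo--Kato theory of Colmez--Nizio\l{} \cite{CN1,CN2}. It attaches functorially to a smooth dagger variety over $\C_p$ a complex with Frobenius. This complex is naturally identified with the de Rham complex after extension of scalars to $\C_p$. For smooth proper varieties it is compared with \'etale cohomology by a period isomorphism that is natural at the level of complexes. In particular, it computes the $\varphi$-module of \eqref{eq:ext}.

For $i=1,2,3$, let $U_i\subset X_{\C_p}$ be the dagger open subset $\{|w_i|\leq1\}$, and put $U=U_1\cup U_2\cup U_3$. By Lemma~\ref{lem:avoid}(i), the map $Y\to X$ factors through $U$. For the induced cover of $Y$ by three open sets, the form $F_1F_2F_3\,\omega_{t,4}\wedge\omega_{t,5}$ is a \v Cech $2$-cocycle. Let
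\[
\eta\in\rH^2(Y,\Omega^2)=\rH^4_{\rm dR}(Y)
\]
be its class.

\begin{prop}\label{prop:tube}
We have $\log_{\rm BK}\AJ_p(z)(\omega_t)=\pm\int_Z\eta$.
\end{prop}

\begin{proof}
The affinoid $\{|w_i|\leq1\}\subset D_i$ is a finite union of closed discs. These are permuted transitively by $\mu_p$, and one of them contains a fixed point, so there is only one. Thus each intersection of some of the $U_i$ is a product with a closed disc as a factor. The corresponding factor $\mu_p$ of $G$ acts trivially on its overconvergent de Rham cohomology.

By Mayer--Vietoris we get $e\rH^*_{\rm dR}(U)=0$, and the same then holds in Hyodo--Kato cohomology. The composite
\[
e\rH^5(X)\simeq e\rH^5(X,U)\to e\rH^5(X,Y)
\]
splits \eqref{eq:ext} and commutes with Frobenius. It therefore induces $s_\varphi$.

Up to sign, the pair $(\omega_{t,i},F_i)$ is a cocycle in the relative de Rham complex of $(X,U_i)$. Multiplying these three cocycles with $\omega_{t,4}\wedge\omega_{t,5}$ gives a lift of $\omega_t$ to $e\rH^5_{\rm dR}(X,U)$. For $\emptyset\neq J\subset\{1,2,3\}$, its component on $\bigcap_{i\in J}U_i$ is
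\[
\pm\prod_{i\in J}F_i\cdot\bigwedge_{i\notin J}\omega_{t,i} .
\]
These forms have degree $5-\#J$, so on the surface $Y$ only the one with $J=\{1,2,3\}$ survives. The lift $\tilde\omega_t$ is represented by $(\omega_t,0)$. Hence the difference in \eqref{eq:log} is $\pm\int_z\eta$. Finally, $\int_z\eta=\int_Z\eta$ because $\eta\in e\rH^4_{\rm dR}(Y)$.
\end{proof}

\subsection{The residue}

\begin{prop}\label{prop:res}
We have $\int_Z\eta\equiv\pm p^7(t^3\Delta(b))^{-1}\pmod{p^8}$.
\end{prop}

\begin{proof}
Let $S\subset(\PP^1)^3$ be the closure of the surface $1-u_2=u_1u_3$. It is the blow-up of $\PP^1_x\times\PP^1_y$ at $(0,\infty)$ and $(\infty,0)$, and the divisor of $dx\wedge dy$ on $S$ is $-\sum_{i=1}^3\{u_i=\infty\}$. The three divisors $\{u_i=\xi_i\}$ have no common point, since $\delta\neq0$. So for $l,m,n\geq1$ the form
\[
\eta_{lmn}=w_1^lw_2^mw_3^n\,dx\wedge dy
\]
is a \v Cech $2$-cocycle for the cover of $S$ by the complements of these divisors.

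Up to a universal sign, the trace of $\eta_{lmn}$ is the sum of its Grothendieck residues along $\{u_1=\xi_1\}\cap\{u_3=\xi_3\}$. This intersection is the single point $(x,y)=(\xi_1,\xi_3)$. The residue there is the coefficient of $(x-\xi_1)^{l-1}(y-\xi_3)^{n-1}$ in the Taylor expansion of
\[
(1-\xi_2-xy)^{-m}.
\]
By \eqref{eq:delta} it lies in $\Z_p$, and for $l=m=n=1$ it equals $\delta^{-1}$.

The map $Z\to S$ has degree $p^4$. By Lemmas~\ref{lem:prim} and \ref{lem:form},
\[
\int_Z\eta=-\frac{p^4}{\gamma_1\gamma_2\gamma_3}\int_S[\psi_1\psi_2\psi_3\,dx\wedge dy],
\]
where the class on the right is taken for the finer cover $\{|w_i|\leq1\}$ of $S$. The series $\psi_i$ converge uniformly on this cover. The trace is continuous on cocycles, because a finite affinoid refinement gives a complex of Banach spaces with finite-dimensional cohomology. We may therefore take traces term by term, and Lemma~\ref{lem:prim} gives
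\[
\int_S[\psi_1\psi_2\psi_3\,dx\wedge dy]\equiv\pm\delta^{-1}\pmod p .
\]
Since $p\gamma_i\equiv tc_i\pmod p$, the result follows from \eqref{eq:delta}.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorems~\ref{thmA} and \ref{thmB}}

\begin{proof}[Proof of Theorem~\ref{thmB}(ii)]
The congruence follows from Propositions~\ref{prop:tube} and \ref{prop:res}.

Suppose that a nonzero multiple of $z$ is algebraically trivial. Over some number field we can then write $z=\Gamma_*D$, where $D$ is a $\Q$-divisor of degree zero on a smooth projective curve $B$, and $\Gamma=e\circ\Gamma$ is a correspondence. The image of
\[
\Gamma_*:\rH^1(B,\Q)\to e\rH^5(X,\Q)
\]
has Hodge types $(3,2)$ and $(2,3)$ only, and so does its span under $e\Q[G]\simeq K$. But $e\rH^5(X,\Q)$ has rank one over $K$, and its complexification contains $\omega_t$, of type $(5,0)$. Hence $\Gamma_*$ vanishes on $\rH^1(B)$. It follows that $\AJ_p(z)$ vanishes over a number field, and so over $\Q$, a contradiction.
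\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Here $(a_i,b_i,c_i)=(-2,1,1)$ for all $i$, and $\Delta(b)=5$. So $b$ is admissible, all five CM types equal $\{1,\dots,(p-1)/2\}$, and both parts of Theorem~\ref{thmB} apply.
\end{proof}

\begin{rem}
Suppose $p$ is regular. Then $\rH^2(\cO_K[1/p],\mathbb F_p)=0$. Over $K$ the reduction of $V$ has trivial semisimplification, so $\rH^2(\Z[1/p],V)=0$. The Euler characteristic formula then shows that, in the setting of Theorem~\ref{thmB}(ii),
\[
1\leq\dim_{\Q_p}\rH^1_f(\Q,V)\leq(p-1)/2 .
\]
For $p=3$, the cycle of Theorem~\ref{thmA} thus spans the $3$-adic Selmer group of the CM newform of weight $6$ and level $27$.
\end{rem}

\subsection{Proof of Theorem~\ref{thmC}}

For $b=(1,1,1,1,-2)$ we have $\Delta(b)=-4$. The first four triples $(a_i,b_i,c_i)$ are permutations of $(1,1,-2)$, and the fifth is $(-2,-2,4)$. The element $t=(p-1)/2$ lies in all five CM types. So both parts of Theorem~\ref{thmB} apply, and it remains to compare root numbers.

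Let $\chi$ be the unitary id\`ele class character attached to $\lambda_0$, and let $K^+$ be the real subfield of $K$. The restriction of $\chi$ to $\mathbb A_{K^+}^\times$ is the quadratic character $\eta_K$ of $K/K^+$. Its conductor divides $\pp^2$, where $\pp$ is the prime above $p$ (see \cite{Weil,GR}). Let $\sigma\in\mathrm{Gal}(K/\Q)$ be given by $\zeta\mapsto\zeta^{-2}$. By the Galois equivariance of Jacobi sums, the two characters to be compared are
\[
\chi_1=\chi^5,\qquad \chi_2=\chi^4\cdot(\chi\circ\sigma).
\]
Both restrict to $\eta_K$ on $\mathbb A_{K^+}^\times$. Choose a non-trivial additive character $\Psi$ of $\mathbb A_K/(K+\mathbb A_{K^+})$. We compare the local root numbers using the formulas in \cite{Tate}.

\emph{Archimedean places.} For odd $n$, the root number of $(z/|z|)^n$ is $i^{|n|}(\pm i)^n$, where the sign $\pm$ is determined by $\Psi$. This depends only on the sign of $n$. That sign is the same for $\chi_1$ and $\chi_2$, since both agree with the sign for $\chi$.

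\emph{Finite places away from $\pp$.} Both characters are unramified there. At an inert place they coincide. The two places above a split place together contribute $1$.

\emph{The place $\pp$.} The extension $K_\pp/K^+_\pp$ is tamely ramified, and $\Psi_\pp$ is trivial on $K_\pp^+$. So the conductor of $\Psi_\pp$ is an even power of $\pp$. Note also that $\sigma$ acts on $\pp/\pp^2$ as multiplication by $-2$. Since $\eta_K$ is ramified at $\pp$, there are two cases.

Suppose first that $\chi$ has conductor $\pp^2$. Write $\chi(1+x)=\Psi_\pp(x/\gamma)$ for $x\in\pp$. Then $\gamma$ has even valuation and is determined modulo $1+\pp$, so we may take $\gamma\in K_\pp^+$. The corresponding elements for $\chi_1$ and $\chi_2$ are $\gamma_1=\gamma/5$ and $\gamma_2=\gamma/2$. The local root numbers are
\[
\chi_j(\gamma_j)\Psi_\pp(\gamma_j^{-1})=\eta_{K,\pp}(\gamma_j),
\]
and their ratio is $\bigl(\frac{10}{p}\bigr)=-1$.

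Suppose now that $\chi$ has conductor $\pp$. Then $\chi$ restricts to the Legendre symbol on the units, and $\chi_2/\chi_1$ is unramified at $\pp$. Its value on a uniformizer $\pi$ is $\chi(\sigma\pi/\pi)=\bigl(\frac{-2}{p}\bigr)=-1$. The conductor exponents of $\chi_1$ and $\Psi_\pp$ have odd sum, so the ratio of the local root numbers is again $-1$.

In both cases the global root numbers are opposite. By Dirichlet's theorem, infinitely many primes satisfy the hypothesis, which completes the proof.\qed

\end{document}
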